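\documentclass[10pt]{amsart}
\usepackage[margin=1.03in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\Th}{\mu_{Th}}
\newcommand{\tS}{\widetilde\Sigma}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Counting solutions of quadratic equations in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

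\begin{abstract}
Let $\Gamma$ be a torsion-free hyperbolic group and let $c\in\Gamma$ be a non-trivial element of commutator length $g$. We prove that the number of ways to write $c$ as a product of $g$ commutators, using elements of total length at most $L$, is asymptotic to a positive multiple of $L^{6g-3}$. For an orientable quadratic equation of genus $g$ with $n$ coefficients, the corresponding count of incompressible solutions has degree $6g-6+3n$.

Both results come from an equidistribution theorem. The rescaled length functions of the homomorphisms from a surface group to $\Gamma$ that kill no simple closed curve converge to a multiple of the Thurston measure. These homomorphisms need not be injective, and their stabilizers in the mapping class group may be infinite.

As a further application, we solve Gromov's problem of counting homotopy classes of $L$-Lipschitz maps in the case of incompressible maps from a closed hyperbolic surface to a closed negatively curved manifold.
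\end{abstract}

\section{Introduction}

\paragraph*{\bf Quadratic equations} Let $\Gamma$ be a torsion-free hyperbolic group, with word length $|\cdot|$. An orientable quadratic equation with non-trivial coefficients $c_1,\dots,c_n\in\Gamma$ has the standard form
\begin{equation}\label{equation}
[x_1,y_1]\cdots[x_g,y_g]\cdot z_1c_1z_1^{-1}\cdots z_{n-1}c_{n-1}z_{n-1}^{-1}\cdot c_n=1 .
\end{equation}
A solution determines a homomorphism to $\Gamma$ from the fundamental group of the surface $\Sigma$ of genus $g$ with $n$ boundary components, and homeomorphisms of $\Sigma$ turn one solution into many. This leads to descriptions of all solutions, due to Culler~\cite{Culler} and Comerford--Edmunds~\cite{ComEd} in free groups and to Grigorchuk--Lysionok~\cite{GL} in hyperbolic groups. Later work bounds the length of a shortest solution~\cite{LyMy} and describes the solution set as a formal language~\cite{CE}. These results leave open how many solutions have length at most $L$. The difficulty is that a complicated homeomorphism can produce a short solution.

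\paragraph*{\bf Counting in orbits} Mirzakhani~\cite{Mir08,Mir16} proved that the number of closed geodesics of length at most $L$ in a mapping class group orbit is asymptotic to a multiple of $L^h$, where
\[ h=6g-6+2n. \]
Erlandsson--Souto~\cite{ES}, Erlandsson--Parlier--Souto~\cite{EPS} and Rafi--Souto~\cite{RaS} extended this to any notion of length that is continuous and positive on the space of geodesic currents. A quasi-isometric embedding of $\pi_1(\Sigma)$ in $\Gamma$ provides such a length. A solution of \eqref{equation} often does not, since it may have a kernel.

\paragraph*{\bf Counting solutions} Our first result concerns the commutator equation.

\begin{Theorem}\label{commutators}
Let $\Gamma$ be a torsion-free hyperbolic group, and let $c\neq1$ be an element of commutator length $g<\infty$. Then
\[ \lim_{L\to\infty}\frac{\#\left\{(x_i,y_i)\in\Gamma^{2g}: [x_1,y_1]\cdots[x_g,y_g]=c,\ \sum_i(|x_i|+|y_i|)\le L\right\}}{L^{6g-3}} \]
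exists, and is positive and finite.
\end{Theorem}

If $g$ exceeds the commutator length, the count is exponential, because one can take $y_g=1$ and $x_g$ arbitrary. In the free group on $a,b$, the theorem gives asymptotically $L^3/\pi^2$ solutions of $[x,y]=[a,b]$; see Example~\ref{rank two}.

\paragraph*{\bf Incompressibility} From now on $\Sigma$ is compact, connected and oriented, $h>0$, and $G=\pi_1(\Sigma)$. We allow $n=0$, except when discussing \eqref{equation}. A homomorphism $\varphi:G\to\Gamma$ is \emph{incompressible} if its image is not cyclic and its kernel contains no homotopically non-trivial simple closed curve. (The first condition follows from the second when $g\ge1$.) Let $\HH$ be the set of $\Gamma$-conjugacy classes of incompressible homomorphisms that send the $j$th boundary curve to a conjugate of $c_j$ for each $j$.

Write $\ell(t)=\lim_k|t^k|/k$, and $\ell_\varphi=\ell\circ\varphi$. Let $\ML$ be the space of measured laminations in the interior of $\Sigma$, and let $\Th$ be the Thurston measure. We identify $\lambda\in\ML$ with the function $i(\lambda,\cdot)$ on $G$.

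\begin{Theorem}\label{equidistribution}
If $\HH$ is non-empty, there is a constant $0<\kappa<\infty$ such that
\[ \lim_{L\to\infty}\frac1{L^h}\sum_{\varphi\in\HH}\delta_{\ell_\varphi/L}=\kappa\cdot\Th . \]
The limit is in the weak-$^\ast$ topology for measures on the closure of $\{\ell_\varphi/L:\varphi\in\HH,\ L>0\}$ in $\R^G$, which is locally compact.
\end{Theorem}

The constant $\kappa$ is a finite sum of Thurston volumes, given in \eqref{kappa}. We set $\kappa=0$ if $\HH$ is empty. Only the product $\kappa\cdot\Th$ appears below, so the normalization of $\Th$ plays no role.

\paragraph*{\bf General equations} The length of a solution of \eqref{equation} is the sum of the lengths of all the unknowns. The unknowns correspond to $2g+n-1$ arcs that cut $\Sigma$ into a disk. Let $I(\lambda)$ be the total intersection number of $\lambda$ with these arcs, and let $r_j$ generate the centralizer of $c_j$.

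\begin{Theorem}\label{solutions}
Suppose $n\ge1$, and let $N(L)$ be the number of incompressible solutions of \eqref{equation} of length at most $L$. Then
\[ \lim_{L\to\infty}\frac{N(L)}{L^{6g-6+3n}}=\frac{2^n\,h!}{(h+n)!}\cdot\frac{\kappa\cdot\Th(\{I\le1\})}{(4g+n-1)\,\ell(r_1)\cdots\ell(r_n)} . \]
The limit is positive as soon as one incompressible solution exists.
\end{Theorem}

\paragraph*{\bf Counting maps} These theorems also hold with $|t|=d(o,to)$, where $o$ is a point in any proper geodesic space $Y$ on which $\Gamma$ acts properly and cocompactly by isometries. Gromov~\cite{Gr78,Gr99} asked for the growth of the number of homotopy classes of $L$-Lipschitz maps between two compact spaces; see~\cite{MW} for simply connected targets. For surfaces, we consider two ways to measure the size $F(\varphi)$ of a class.
\begin{enumerate}
\item[(a)] $\Sigma$ is a closed hyperbolic surface and $Y$ is the universal cover of a closed negatively curved manifold $M$. Then $F(\varphi)$ is the least Lipschitz constant of a map $\Sigma\to M$ that induces $\varphi$.
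\item[(b)] $\Sigma$ and $Y$ are arbitrary. Fix $p\ge1$ and a finite connected graph in $\Sigma$ that carries $G$, with edge weights $w(e)>0$. Then $F(\varphi)$ is the infimum of $\left(\sum_e w(e)\,d(u(e^-),u(e^+))^p\right)^{1/p}$ over $\varphi$-equivariant maps $u$ from the lifted vertices to $Y$. This is weighted length for $p=1$, and the square root of discrete harmonic energy for $p=2$.
\end{enumerate}
In both cases, define $F(\lambda)$ in the same way, using equivariant maps to the completion of the dual tree $T_\lambda$.

\begin{Theorem}\label{maps}
In cases \textup{(a)} and \textup{(b)}, we have $0<\Th(\{F\le1\})<\infty$ and
\[ \lim_{L\to\infty}\frac{\#\{\varphi\in\HH:F(\varphi)\le L\}}{L^h}=\kappa\cdot\Th(\{F\le1\}). \]
\end{Theorem}

\paragraph*{\bf Technical difficulties} The solution $(a,b,a,b)$ of $[x_1,y_1][x_2,y_2]=[a,b]^2$ shows what has to be overcome. It gives a class $\rho\in\HH$ with the following features.
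\begin{itemize}
\item It has a kernel, so $\ell_\rho$ vanishes on some closed curves.
\item It is fixed by the product of the Dehn twists about the two handles, so infinitely many mapping classes $f$ give the same $\rho\circ f$.
\end{itemize}
We show that every coset of the stabilizer of $\rho$ contains an efficient mapping class, one that is short and creates no cancellation along a chosen curve. We then spread unit mass over the efficient elements of each coset, in a way that has a limit at almost every lamination. The weighted count over the whole mapping class group can then be evaluated. We obtain no error terms, and we do not treat groups with torsion or non-orientable equations.

\subsection{Connections to other work}
The closest earlier results count markings of a single hyperbolic surface, which is the case $\Gamma=G$ and $\rho=\mathrm{id}$. There, Theorem~\ref{maps}(a) is the lattice point count for the Thurston metric of Rafi--Souto~\cite{RaS}, and Theorem~\ref{maps}(b) for weighted lengths of triangulations is due to Aougab--Athreya~\cite{AA}. Lowe--Marques--Neves~\cite{LMN} count minimal Lagrangians in products of surfaces in terms of Mirzakhani functions. We have not found Theorem~\ref{commutators} in the literature, even for free groups.

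The finiteness of the number of mapping class group orbits in $\HH$ is known, by work of Thurston, Gromov, Culler~\cite{Culler} and Delzant~\cite{Delzant}; Proposition~\ref{efficient} is a quantitative form of it. For free groups, Bestvina--Feighn~\cite{BF} study the number of these orbits and Magee--Puder~\cite{MP} study their stabilizers. The complementary problem of counting elements $c$ of given commutator length is treated in~\cite{Park,ES2,CCN}. Realized laminations, and the continuity of length at them, come from the work of Thurston, Bonahon~\cite{Bonahon} and Brock~\cite{Brock} on Kleinian groups.

\subsection{Outline}
Section~\ref{prelim} collects the results that we quote. Section~\ref{markings} constructs efficient markings. Section~\ref{realized} studies the laminations along which a homomorphism has no cancellation, and Section~\ref{weights} uses them to define the weights. Section~\ref{main section} proves Theorem~\ref{equidistribution}, and Section~\ref{applications} deduces the other three theorems.

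\section{Preliminaries}\label{prelim}

The letter $C$ denotes a constant that depends only on the fixed data and may change from line to line.

\subsection{Hyperbolic groups}
We use the following standard facts; see~\cite{BH,CDP}.
\begin{enumerate}
\item[(H1)] For $t\ne1$, the centralizer $Z(t)$ is infinite cyclic and malnormal, and it is the stabilizer of either fixed point of $t$ in $\partial Y$. In particular, square roots in $\Gamma$ are unique. For fixed $t$ and $R$, the sets $N_R(Z(t)o)\cap uN_R(Z(t)o)$ with $u\notin Z(t)$ have bounded diameter.
\item[(H2)] The function $\ell$ has a positive lower bound on $\Gamma\setminus\{1\}$. Uniformly in $t$ and $y\in Y$, we have $\ell(t)=\max\{0,d(y,t^2y)-d(y,ty)\}+O(1)$. For fixed $t\neq1$, we have $|t^k|=|k|\ell(t)+O(1)$ and $d(y,ty)=2d(y,Z(t)o)+O(1)$.
\item[(H3)] Each $t$ is conjugated to a shortest word in its conjugacy class by an element of length at most $C|t|$. The bi-infinite powers of these shortest words, for $t\neq1$, are uniform quasi-geodesics.
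\item[(H4)] Quasi-geodesics stay uniformly close to geodesics. A path that is a quasi-geodesic on all subpaths of a large enough length is a global quasi-geodesic.
\end{enumerate}

\paragraph*{\bf Canonical representatives} Fix a finite generating set of $\Gamma$. The next result is \cite[Theorem 4.2 and Corollary 4.4]{RiS}. For the quasi-geodesic property see also \cite[Lemma 5.2]{DKM} and \cite[\S3]{CE}.

\begin{Theorem}[Rips--Sela]\label{canonical}
For each $q$ there is a $K$ with the following property. Suppose $t_1,\dots,t_m\in\Gamma$ satisfy $q$ given relations of the form $t_it_j=t_k$. Then the $t_i$ are represented by $(K,K)$-quasi-geodesic words $\theta_i$ such that, for each of these relations, $\theta_i\theta_j\theta_k^{-1}$ is conjugate in the free group to a word of length at most $K$.
\end{Theorem}

\subsection{Currents and laminations}
Give $\Sigma$ a hyperbolic metric with geodesic boundary, and let $\tS$ be its universal cover. Let $\MCG$ be the group of isotopy classes of orientation-preserving homeomorphisms that preserve each boundary component. Isotopies may move the boundary. This group acts on $\HH$ by precomposition.

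A \emph{current} is a finite measure on $T^1\Sigma$ that is invariant under the geodesic flow and the flip. Its mass is its length $\ell_\Sigma$. The intersection form $i$ is continuous on currents. We identify curves with their geodesics and with the associated currents. Non-peripheral closed geodesics with a given number of self-crossings avoid a fixed collar of $\partial\Sigma$. See~\cite{ES} for this background.

\paragraph*{\bf A reference multicurve} Fix a finite generating set $S$ of $G$. Let $\gamma_0$ be a filling finite sum of primitive non-peripheral curves. We require it to contain a simple curve $\gamma_1$, and also the primitive root of each non-trivial non-peripheral element of $S\cup S^2$. For $f\in\MCG$, put
\[ \|f\|=i(f\gamma_0,\gamma_0)=\|f^{-1}\|,\qquad \xi(f)=\frac{f\gamma_0}{\|f\|}. \]
The closure $\CC$ of $\R_{>0}\cdot\MCG\cdot\gamma_0$ is an invariant cone of currents, all supported outside a fixed collar. On $\CC$, the function $i(\cdot,\gamma_0)$ is comparable to $\ell_\Sigma$. So the sets
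\[ B=\{\eta\in\CC:i(\eta,\gamma_0)\le1\},\qquad P=\{\eta\in\CC:i(\eta,\gamma_0)=1\} \]
are compact. Only finitely many $f$ have $\|f\|$ below any given bound.

\begin{Theorem}[Erlandsson--Souto {\cite[Theorem 8.1]{ES}}]\label{ES theorem}
There is $b>0$ such that $L^{-h}\sum_{f\in\MCG}\delta_{f\gamma_0/L}$ converges weak-$^\ast$ to $b\cdot\Th$ as $L\to\infty$.
\end{Theorem}

The measure $\Th$ has full support in $\ML$, so $\ML\subset\CC$. It scales with degree $h$, and it is invariant and ergodic under $\MCG$~\cite{Masur85,LiMi}.

\paragraph*{\bf Generic laminations} We call $\lambda\in\ML$ \emph{generic} if it is minimal and uniquely ergodic, and its complement consists of ideal triangles and of one crown with a single spike around each boundary component. On the one-holed torus we ask instead that the complement be one crown with two spikes. Generic laminations form an invariant set of full measure~\cite{Masur82,Kerckhoff}.

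\subsection{Limit trees}
Define the \emph{size} of $\varphi\in\HH$ to be $\|\varphi\|=\ell_\varphi(\gamma_0)$, summing over the components of $\gamma_0$. Since $\varphi(\gamma_1)\ne1$, sizes have a positive lower bound.

\begin{lemma}\label{size}
Every class in $\HH$ has a representative with $|\varphi(s)|\le C\|\varphi\|$ for all $s\in S$.
\end{lemma}

\begin{proof}
Otherwise there are $\varphi_k$, each minimizing $M_k=\max_{s\in S}|\varphi_k(s)|$ in its class, with $M_k/\|\varphi_k\|\to\infty$. An ultralimit of $(Y,d/M_k,o)$ is an $\R$-tree on which $G$ acts. By minimality and cocompactness, the action has no global fixed point. By (H2) and the choice of $\gamma_0$, every element of $S\cup S^2$ has a fixed point. This contradicts Serre's lemma.
\end{proof}

In particular $\ell_\varphi(\gamma)\le C_\gamma\|\varphi\|$ for each $\gamma\in G$. This gives the local compactness asserted in Theorem~\ref{equidistribution}.

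\begin{Def}
A sequence $(\varphi_k,L_k)$, with $\varphi_k\in\HH$ and $L_k\to\infty$, \textbf{converges to} $\lambda\in\ML$ if $\ell_{\varphi_k}(\gamma)/L_k\to i(\lambda,\gamma)$ for every $\gamma\in G$.
\end{Def}

\begin{lemma}\label{tree}
Suppose $(\varphi_k,L_k)$ converges to a generic $\lambda$. Choose any representatives with $|\varphi_k(s)|=O(L_k)$ for $s\in S$. Then every ultralimit $T$ of $(Y,d/L_k,o)$ is a complete $\R$-tree with a $G$-action, and $T$ contains an equivariant isometric copy of $T_\lambda$.
\end{lemma}

\begin{proof}
By (H2), the translation length function of $T$ is $i(\lambda,\cdot)$. The action on $T_\lambda$ is minimal and irreducible. By Culler--Morgan~\cite{CM}, it is isomorphic to the action on the minimal subtree of $T$.
\end{proof}

\subsection{Passing to the limit}
We need the following form of the continuous mapping theorem.

\begin{lemma}\label{mapping}
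Let $Z$ be a locally compact separable metric space, and let $J$ be a countable set. Let $z_L:J\to Z$ be maps such that $L^{-h}\sum_j\delta_{z_L(j)}\to m$ weak-$^\ast$. Let $W_L:J\to[0,C]$ vanish unless $z_L(j)$ lies in a fixed compact set, and let $W$ be a Borel function on $Z$. Suppose that, for $m$-almost every $z$, we have $W_{L_k}(j_k)\to W(z)$ whenever $L_k\to\infty$ and $z_{L_k}(j_k)\to z$. Then $L^{-h}\sum_jW_L(j)\to\int W\,dm$.
\end{lemma}

\begin{proof}
Fix $L_k\to\infty$, and multiply all the measures by a continuous compactly supported cutoff that equals $1$ on the given compact set. This changes neither side. If the limiting mass is zero, we are done. Otherwise normalize to probability measures. Skorokhod's theorem gives random indices $j_k$ such that $z_{L_k}(j_k)$ converges almost surely, and bounded convergence applies.
\end{proof}

\section{Efficient markings}\label{markings}

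\paragraph*{\bf Measuring cancellation} Fix a homomorphism $\rho$ representing a class in $\HH$. Choose a $\rho$-equivariant map $U:\tS\to Y$ that is bounded on a fundamental domain. We replace $d(U(x),U(y))$ by a continuous function. Take a continuous compactly supported $\beta\ge0$ on $\tS$ whose $G$-translates sum to $1$, and set
\[ D(x,y)=\sum_{p,q\in G}\beta(p^{-1}x)\,\beta(q^{-1}y)\,d(\rho(p)o,\rho(q)o). \]
Then $D$ is continuous, symmetric and $G$-invariant, and it satisfies the triangle inequality. It differs from $d(U(x),U(y))$ by a bounded amount, so $D\le Cd+C$.

\begin{Def}
A complete geodesic in $\tS$, or its image in $\Sigma$, is \textbf{$K$-straight} for $\rho$ if all points $x,y$ on it satisfy
\begin{equation}\label{straight}
D(x,y)\ge d(x,y)/K-K .
\end{equation}
It is \textbf{straight} if this holds for some $K$.
\end{Def}

In these terms, (H4) says:
\begin{enumerate}
\item[(LG)] For each $K$ there are $R$ and $K'$ such that a geodesic is $K'$-straight whenever \eqref{straight} holds for all pairs of its points at distance at most $R$.
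\end{enumerate}
Suppose a compact flow-invariant subset of $T^1\Sigma$ consists of $K$-straight geodesics. Applying (LG) to $K+1$ shows that the geodesics contained in a small neighborhood of this set are uniformly straight.

\begin{Prop}\label{efficient}
The set $\HH$ is a finite union of $\MCG$-orbits. For each $\rho\in\HH$ there is $K_1$ such that every $\varphi$ in the orbit of $\rho$ can be written as $\rho\circ f$, where
\[ \|f\|\le K_1\|\varphi\| \qquad\text{and}\qquad f\gamma_1\text{ is $K_1$-straight for }\rho. \]
\end{Prop}

\paragraph*{\bf Pictures} The proof uses the duals of van Kampen diagrams. A \emph{picture} on $\Sigma$ is a finite union of disjoint disks, called vertices, together with disjoint circles and arcs. The arcs end on the vertices or on $\partial\Sigma$. Each circle and arc is co-oriented and labeled by a generator of $\Gamma$. The word read around each vertex must be trivial in $\Gamma$.

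A path that is transverse to a picture and misses its vertices reads a word. The value of this word in $\Gamma$ depends only on the homotopy class of the path. So a picture induces a conjugacy class of homomorphisms $G\to\Gamma$.

\begin{proof}[Proof of Proposition~\ref{efficient}]
Fix a simplicial triangulation of $\Sigma$ in which $\gamma_1$ and the boundary components are disjoint edge cycles. Order its vertices, and orient the edges accordingly. Let $\varphi\in\HH$. All constants in this proof are independent of $\varphi$.

\emph{Step 1: labels.} Using Lemma~\ref{size} and a maximal tree, represent $\varphi$ by a $\Gamma$-valued cocycle whose edge labels have length at most $C\|\varphi\|$. Now change the cocycle at the vertices of the $n+1$ distinguished cycles. We arrange that on each cycle, all edges but one carry the identity, and the remaining edge carries a shortest element of its conjugacy class. By (H3), all labels still have length at most $C\|\varphi\|$. The labels on $\partial\Sigma$ now have bounded length.

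Each triangle gives a relation $t_it_j=t_k$. Write on each edge the word supplied by Theorem~\ref{canonical}. These words have length at most $C\|\varphi\|$, and those on $\partial\Sigma$ have bounded length. A quasi-geodesic word for the identity has bounded length, and a quasi-geodesic word fellow-travels a geodesic one. So by (H3), the bi-infinite periodic word read along $\gamma_1$ is a uniform quasi-geodesic.

\emph{Step 2: a picture.} Cyclically reduce the boundary word of each triangle in the free group. The cancellations pair off letters by disjoint arcs in the triangle. At most $K$ letters remain, and they spell the identity of $\Gamma$. Join them to a vertex inside the triangle. These pieces fit together into a picture $\Lambda$ that induces $\varphi$. It has boundedly many vertices, each of bounded valence, and boundedly many endpoints on $\partial\Sigma$. Hence it has boundedly many arcs.

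\emph{Step 3: removing circles.} A parallel copy of a circle of $\Lambda$ misses $\Lambda$, so it lies in the kernel of $\varphi$. By incompressibility, the circle bounds a disk. Erase the maximal such disks together with their contents, and call the result $\Lambda'$. Every loop can be homotoped off these disks, so $\Lambda'$ still induces $\varphi$.

The word that $\gamma_1$ reads on $\Lambda'$ is obtained from the old word by deleting subwords that are trivial in $\Gamma$. Such deletions preserve the quasi-geodesic inequality. The components of $\gamma_0$ are homotopic to fixed edge loops, and these cross $\Lambda'$ at most $C\|\varphi\|$ times.

\emph{Step 4: finitely many models.} The picture $\Lambda'$ has no circles, and it has boundedly many arcs and vertices. So there is a finite list $\Lambda_1,\dots,\Lambda_m$ of pictures such that $f(\Lambda')=\Lambda_i$ for some $i$ and some homeomorphism $f$ representing an element of $\MCG$. Keep only the $\Lambda_i$ that occur, and let $\rho_i\in\HH$ be the class induced by $\Lambda_i$. Then $\varphi=\rho_i\circ f$. This proves the first assertion.

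No complementary region of $\Lambda_i$ contains a homotopically non-trivial simple closed curve. So each region has trivial image in $G$, and its lifts to $\tS$ have bounded diameter. A curve that crosses $\Lambda_i$ at most $N$ times therefore has a representative of length at most $CN$. This gives $\|f\|\le C\|\varphi\|$.

Next, lift the image of the cycle $\gamma_1$ under $f$ to $\tS$. Choose points $x_j$, $j\in\Z$, in the successive regions that it visits. Then $d(x_j,x_{j+1})\le C$. By Step 3, the function $D$ for $\rho_i$ satisfies $D(x_j,x_k)\ge|j-k|/C-C$. Since $D\le Cd+C$, the sequence $(x_j)$ is a uniform quasi-geodesic in $\tS$. It stays uniformly close to a lift of the geodesic $f\gamma_1$, which is therefore $C$-straight for $\rho_i$.

Finally, if $\rho_i=\rho\circ t$ with $t\in\MCG$, replace $f$ by $tf$. A lift of $t$ is a quasi-isometry of $\tS$ that matches the functions $D$ for $\rho_i$ and $\rho$ up to bounded error. So both estimates persist with larger constants.
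\end{proof}

\section{Realized laminations}\label{realized}

We continue to fix $\rho$. A generic lamination is \textbf{realized} if its leaves are $K$-straight for some common $K$. Let $\RR$ be the set of realized generic laminations.

\subsection{Lengths of currents}
For a unit vector $v$ with lifted geodesic $x_v$, put $D_R(v)=D(x_v(0),x_v(R))$. By subadditivity, we can define a Borel function on currents by
\[ \ell_\rho(\eta)=\lim_{R\to\infty}\frac1R\int D_R\,d\eta. \]
On closed curves this agrees with the earlier definition.

Suppose the support of $\eta$ is $K$-straight. By (H4), $D$ is additive along its geodesics up to an error $C(K)$. Hence
\[ 0\le\frac1R\int D_R\,d\eta-\ell_\rho(\eta)\le\frac{C(K)\,\ell_\Sigma(\eta)}R. \]
It follows that \emph{$\ell_\rho$ is continuous on the set of currents with $K$-straight support, and $\ell_\rho\ge\ell_\Sigma/K$ there.}

\subsection{Diagonals}
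Let $\lambda$ be generic. List the spikes of a lifted crown in order as $\zeta_i$, $i\in\Z$. The stabilizer of this crown is generated by a peripheral element $\partial$. It shifts the indices by one, or by two on the one-holed torus. A \emph{diagonal} is a geodesic from $\zeta_i$ to $\zeta_j$ with $|i-j|\ge2$, or its image in $\Sigma$.

\begin{lemma}\label{no crossing}
Let $\nu$ be a non-empty compact flow- and flip-invariant set of geodesics. Suppose they avoid a collar of $\partial\Sigma$ and do not cross $\lambda$. Then $\nu$ is the union of the support of $\lambda$ and finitely many diagonals. Every current supported in $\nu$ is a multiple of $\lambda$.
\end{lemma}

\begin{proof}
A geodesic that does not cross $\lambda$ is a leaf, or a diagonal, or is equal or asymptotic to a boundary component. The last kind enters every collar. Diagonals with $|i-j|$ large enter the given collar, and this leaves finitely many in $\Sigma$. By minimality, $\nu$ contains every leaf. A finite invariant measure gives no mass to a single non-closed orbit, so unique ergodicity finishes the proof.
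\end{proof}

\begin{lemma}\label{diagonals}
If $\lambda\in\RR$, then every diagonal of $\lambda$ is straight.
\end{lemma}

\begin{proof}
The map $U$ sends each half-leaf to a quasi-geodesic ray. This assigns equivariantly a point $\hat\rho(\zeta)\in\partial Y$ to each endpoint $\zeta$ of a leaf. The two ends of a leaf have different images. A diagonal is asymptotic to leaves at both ends, so it suffices to show that $\hat\rho$ is injective on the spikes of a lifted crown.

Suppose the crown has one spike. Then $\zeta_0$ and $\partial\zeta_0$ are joined by a leaf, so $\rho(\partial)$ does not fix $\hat\rho(\zeta_0)$. By (H1), no non-zero power of $\rho(\partial)$ fixes it either. This proves injectivity.

Now let $\Sigma$ be the one-holed torus. We use the classical coding of leaves by Sturmian words; see~\cite{Series} and \cite[Chapter 2]{Lothaire}. For a suitable basis $a,b$ of $G$, the two boundary leaves read $\tilde u\,ab\,u$ and $\tilde u\,ba\,u$. Here $u$ is the characteristic word of the slope of $\lambda$, and $\tilde u$ is its mirror image. So the spikes of one parity are $G$-translates of $u$, and those of the other parity are $G$-translates of the word $\bar u$ obtained by inverting each letter of $u$. It is enough to prove two claims.

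\emph{First, $\hat\rho(u)$ and $\hat\rho(\bar u)$ have trivial stabilizers in $\Gamma$.} Suppose $t\ne1$ fixes $\hat\rho(u)$. Then the points $\rho(p)o$, for $p$ a prefix of $u$, lie in some $N_R(Z(t)o)$. Let $s_k$ be the standard words of $u$. Their lengths tend to infinity, each pair $s_{k-1},s_k$ is a basis of $G$, and both $s_{k-1}$ and $s_ks_{k-1}$ are prefixes of $u$ for large $k$. Thus the diameter of $N_R(Z(t)o)\cap\rho(s_k)N_R(Z(t)o)$ tends to infinity. By (H1), $\rho(s_k)\in Z(t)$ for all large $k$. So $\rho$ has cyclic image, a contradiction. The argument for $\bar u$ is the same.

\emph{Second, $t\hat\rho(u)\ne\hat\rho(\bar u)$ for all $t\in\Gamma$.} Suppose equality holds. The word $u$ has arbitrarily long palindromic prefixes $p$, and for these $p^{-1}$ is a prefix of $\bar u$. The points $t\rho(p)o$ and $\rho(p)^{-1}o$ then lie on asymptotic quasi-geodesic rays, and their distances from $o$ differ by at most $|t|$. So they are a bounded distance apart, which means that $|\rho(p)t\rho(p)|$ is bounded. Hence $(\rho(p)t)^2$ takes finitely many values. By uniqueness of square roots, so does $\rho(p)$. This contradicts $|\rho(p)|\to\infty$.
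\end{proof}

\subsection{Sequences of mapping classes}
For generic $\lambda$, write $f_k\to\lambda$ if $\xi(f_k)\to\lambda/i(\lambda,\gamma_0)$. This forces $\|f_k\|\to\infty$. By Theorem~\ref{ES theorem}, every generic $\lambda$ is such a limit.

\begin{lemma}\label{sequences}
Suppose $f_k\to\lambda$, and let $\gamma$ be a non-peripheral curve. Then:
\begin{enumerate}
\item $f_k\gamma/i(f_k\gamma,\gamma_0)\to\lambda/i(\lambda,\gamma_0)$;
\item if $\gamma$ is simple, the geodesics $f_k\gamma$ converge to the support of $\lambda$ in the Hausdorff topology;
\item if $\lambda\in\RR$, then $\ell_\rho(f_k\gamma)/i(f_k\gamma,\gamma_0)\to\ell_\rho(\lambda)/i(\lambda,\gamma_0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is primitive. We may also pass to a subsequence along which the geodesics $f_k\gamma$ have a Hausdorff limit $\nu$ in $T^1\Sigma$. They avoid a fixed collar.

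Suppose a geodesic of $\nu$ crosses $\lambda$. Then there is $\epsilon>0$ such that, for large $k$, a short segment of $f_k\gamma$ crosses $f_k\gamma_0$ at least $\epsilon\|f_k\|$ times. This is impossible, since $i(f_k\gamma,f_k\gamma_0)$ is constant. So Lemma~\ref{no crossing} applies to $\nu$, and it gives (1).

If $\gamma$ is simple, then $\nu$ is a lamination. The shift $\zeta_i\mapsto\zeta_{i+1}$ of a lifted crown is induced by an isometry that preserves the lift of $\nu$. This isometry is $\partial$, or, on the one-holed torus, a lift of the elliptic involution, which preserves every simple closed geodesic. A diagonal crosses its image under the shift. So $\nu$ contains no diagonals, which proves (2).

If $\lambda\in\RR$, then Lemma~\ref{diagonals} shows that $\nu$ is uniformly straight. By (LG), so are the geodesics $f_k\gamma$ for large $k$. Now (3) follows from (1) and the continuity of $\ell_\rho$ on such currents.
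\end{proof}

\subsection{There are many realized laminations}
The next proof combines two known devices. Pants decompositions with non-elementary pieces were used by Gallo--Kapovich--Marden~\cite{GKM}, and the use of high powers to prevent cancellation goes back to Baumslag~\cite{Baumslag}.

\begin{Prop}\label{positive}
We have $\Th(\RR)>0$.
\end{Prop}

\begin{proof}
Call a pair of pants \emph{cyclic} if its fundamental group has cyclic image under $\rho$. Take a pants decomposition with as few cyclic pants as possible. We claim that it has none.

Suppose that all pants are cyclic. Adjacent lifts of pants to $\tS$ share an element with non-trivial image. So the images of all their stabilizers lie in one maximal cyclic subgroup. This subgroup is normalized by $\rho(G)$, and hence contains it, a contradiction.

So if the claim fails, a cyclic pair of pants is adjacent to a non-cyclic one. Together they form a four-holed sphere with group $\langle a_1,a_2,a_3,a_4\mid a_1a_2a_3a_4\rangle$. Here $\rho(a_1)$ and $\rho(a_2)$ are non-trivial elements of a maximal cyclic subgroup $Z$, and $\rho(a_3),\rho(a_4)\notin Z$. Replace the curve $a_1a_2$ by $a_2a_3$. The two new pants have groups $\langle a_2,a_3\rangle$ and $\langle a_4,a_1\rangle$, so neither is cyclic. This contradicts minimality and proves the claim.

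Now consider an essential simple arc in one of the pants, with both ends on pants curves. A lift of it joins two lifts of pants curves, with stabilizers $\langle\alpha\rangle$ and $\langle\alpha'\rangle$. Either $\alpha$ and $\alpha'$ generate the group of the pants, or $\alpha'=a\alpha^{\pm1}a^{-1}$ where $\alpha$ and $a$ generate it. In both cases (H1) shows that $\rho(\alpha)$ and $\rho(\alpha')$ have no common fixed point in $\partial Y$.

Let $\lambda$ be generic, and choose a base point on each pants curve. The pants curves cut the leaves of $\lambda$ into essential simple arcs of bounded length. So every leaf is boundedly homotopic to a concatenation $\cdots e_0e_1e_2\cdots$ of paths between base points, drawn from a finite set of arcs of the kind just considered. Let $\tau$ be the product of the Dehn twists about the pants curves. The corresponding leaf of $\tau^N\lambda$ has the same endpoints as a lift of
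\[ \cdots e_0\,\alpha_0^{\pm N}e_1\,\alpha_1^{\pm N}e_2\cdots, \]
where $\alpha_j$ is the pants curve at the end of $e_j$.

There is $\epsilon>0$ such that every subpath of length at most $\epsilon N$ lies in a path of the form $\alpha^{\pm\infty}e\,\alpha'^{\pm\infty}$. There are finitely many such paths in $\Sigma$. By the previous paragraph, $U$ maps their lifts to quasi-geodesics. So by (H4), for large $N$, the map $U$ sends all the displayed paths to uniform quasi-geodesics. The paths are then themselves uniform quasi-geodesics in $\tS$, so they stay close to the leaves of $\tau^N\lambda$. Thus $\tau^N\lambda\in\RR$.

We have shown that the sets $\tau^{-N}\RR$ cover the generic laminations. Since $\tau$ preserves $\Th$, the proposition follows.
\end{proof}

\section{Weights on cosets}\label{weights}

The orbit of $\rho$ is the set of cosets $\Stab(\rho)f$. We now replace a sum over these cosets by a weighted sum over $\MCG$.

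\begin{Prop}\label{weight}
There are functions $\chi:\MCG\to[0,1]$ and $\chi:\ML\to[0,1]$, the second Borel and invariant under scaling, with the following properties.
\begin{enumerate}
\item $\sum_{s\in\Stab(\rho)}\chi(sf)=1$ for every $f\in\MCG$.
\item If $\chi(f)>0$, then $\|f\|\le C\|\rho\circ f\|$.
\item If $\lambda$ is generic and $f_k\to\lambda$, then $\chi(f_k)\to\chi(\lambda)$.
\item The set $\{\chi>0\}\subset\ML$ has positive measure and lies in $\RR$. On it, $\ell_\rho\ge\ell_\Sigma/C$.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $K_1$ from Proposition~\ref{efficient}. Put $K=K_1+1$, and let $R$ and $K'$ be given by (LG). For a compact flow-invariant set $\nu$ of geodesics, define
\[ q(\nu)=\min\left(D(x,y)-d(x,y)/K+K\right),\qquad\psi(\nu)=\max\{0,\min\{1,q(\nu)\}\}. \]
The minimum defining $q$ is over pairs of points at distance at most $R$ on a lifted geodesic of $\nu$. The function $\psi$ is continuous in the Hausdorff topology. If $\nu$ is $K_1$-straight, then $\psi(\nu)=1$. If $\psi(\nu)>0$, then $\nu$ is $K'$-straight. For a lamination $\lambda$, let $\psi(\lambda)$ be the value on its support.

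Choose $K_2\ge K_1$ so large that $K_2\,\ell_\Sigma(\eta)>K'\,i(\eta,\gamma_0)$ for all non-zero currents $\eta$. For $f\in\MCG$, put
\[ \psi(f)=\begin{cases}\psi(f\gamma_1)&\text{if }\|f\|\le K_2\|\rho\circ f\|,\\0&\text{otherwise,}\end{cases}
\qquad\qquad \chi(f)=\frac{\psi(f)}{\sum_{s\in\Stab(\rho)}\psi(sf)}. \]
The denominator has finitely many non-zero terms, and it is at least $1$ by Proposition~\ref{efficient}. This gives (1) and (2).

\emph{The numerator converges.} Suppose $f_k\to\lambda$. By Lemma~\ref{sequences}(2), $\psi(f_k\gamma_1)\to\psi(\lambda)$. If $\psi(\lambda)>0$, then $\lambda$ is $K'$-straight, and Lemma~\ref{sequences}(3) gives
\[ \frac{\|\rho\circ f_k\|}{\|f_k\|}\longrightarrow\frac{\ell_\rho(\lambda)}{i(\lambda,\gamma_0)}>\frac1{K_2}. \]
So $\psi(f_k)\to\psi(\lambda)$ in all cases. Likewise $\psi(sf_k)\to\psi(s\lambda)$ for each fixed $s$.

\emph{The denominator converges if $\lambda\in\RR$.} We claim that only finitely many $s\in\Stab(\rho)$ satisfy $\psi(sf_k)>0$ for some $k$. Otherwise, after passing to a subsequence, there are $s_k\in\Stab(\rho)$ with $\|s_k\|\to\infty$ and $\psi(s_kf_k)>0$. Then
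\[ i\left(\xi(f_k),\xi(s_k^{-1})\right)=\frac{\|s_kf_k\|}{\|f_k\|\,\|s_k\|}\le\frac{K_2\|\rho\circ f_k\|}{\|f_k\|\,\|s_k\|}\le\frac C{\|s_k\|}\longrightarrow0. \]
So no accumulation point of $\xi(s_k^{-1})$ crosses $\lambda$, and Lemma~\ref{no crossing} shows that $s_k^{-1}\to\lambda$. By Lemma~\ref{sequences}(3), the ratio $\|\rho\circ s_k^{-1}\|/\|s_k\|$ has a positive limit. But its numerator is the constant $\|\rho\|$. This contradiction proves the claim. It follows that
\[ \sum_{s\in\Stab(\rho)}\psi(sf_k)\longrightarrow\sum_{s\in\Stab(\rho)}\psi(s\lambda)\in[1,\infty). \]

Define $\chi(\lambda)=\psi(\lambda)/\sum_s\psi(s\lambda)$ on $\RR$, and $\chi=0$ elsewhere. We have proved (3) for $\lambda\in\RR$. If $\lambda$ is generic and not realized, then $\chi(f_k)\le\psi(f_k)\to\psi(\lambda)=0$, so (3) holds again.

Finally, every $\lambda\in\RR$ has a translate $s\lambda$ with $\psi(s\lambda)>0$, and hence with $\chi(s\lambda)>0$. So countably many translates of $\{\chi>0\}$ cover $\RR$, and this set has positive measure by Proposition~\ref{positive}. Its elements are $K'$-straight. This proves (4).
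\end{proof}

\section{The main counting result}\label{main section}

We prove Theorem~\ref{equidistribution} in a form that allows discontinuous test functions.

\begin{Theorem}\label{main}
There is a finite constant $\kappa$, positive if $\HH$ is non-empty, with the following property. Let $W(\varphi,L)\ge0$ be a bounded function on $\HH\times[1,\infty)$ that vanishes when $\|\varphi\|>CL$. Let $W_\infty\ge0$ be a Borel function on $\ML$. Suppose that, for almost every $\lambda$, we have $W(\varphi_k,L_k)\to W_\infty(\lambda)$ whenever $(\varphi_k,L_k)$ converges to $\lambda$. Then
\[ \lim_{L\to\infty}\frac1{L^h}\sum_{\varphi\in\HH}W(\varphi,L)=\kappa\int W_\infty\,d\Th . \]
The same holds for each $\MCG$-orbit in $\HH$ separately.
\end{Theorem}

\subsection{A mapping class and its inverse}
The weight $\chi(f)$ is governed by $f\gamma_0$, while the length function of $\rho\circ f$ is governed by $f^{-1}\gamma_0$. We need to know that these two currents are asymptotically independent. For the Teichm\"uller metric, the analogous statement is due to Athreya--Bufetov--Eskin--Mirzakhani~\cite{ABEM}. Let $\vartheta$ be the probability measure on $P$ given by $\vartheta(E)=\Th((0,1]\cdot E)/\Th(B)$.

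\begin{lemma}\label{two sided}
As $L\to\infty$, the measures $m_L=L^{-h}\sum_{f\in\MCG}\delta_{(\xi(f),\,f^{-1}\gamma_0/L)}$ on $P\times\CC$ converge to $b\cdot\vartheta\otimes\Th$.
\end{lemma}

\begin{proof}
The second marginals converge to $b\cdot\Th$ by Theorem~\ref{ES theorem}. Since $P$ is compact, the family $(m_L)$ is precompact. Let $m$ be a limit along some sequence $L\to\infty$. Fix a continuous function $u:P\to[0,1]$, and let $m^u$ be the second marginal of $u\cdot m$. Then $m^u\le b\cdot\Th$.

We claim that $m^u$ is invariant. Take $t\in\MCG$ and $\Phi\in C_c(\CC)$. Substituting $ft$ for $f$ gives
\[ \left|\int u\otimes(\Phi\circ t-\Phi)\,dm_L\right|\le\frac C{L^h}\sum_{\|f\|\le CL}\left|u(\xi(ft))-u(\xi(f))\right|. \]
Suppose $f_k\gamma_0/L_k$ converges to a generic lamination. Applying Lemma~\ref{sequences}(1) to the components of $t\gamma_0$ shows that $\xi(f_kt)$ and $\xi(f_k)$ have the same limit. So the right side tends to $0$, by Theorem~\ref{ES theorem} and Lemma~\ref{mapping}. This proves the claim.

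By ergodicity, $m^u$ is a multiple of $\Th$. To find the multiple, evaluate on $B$, whose boundary is null. Using $\|f^{-1}\|=\|f\|$ and Theorem~\ref{ES theorem} again, we get
\[ m^u(B)=\lim\frac1{L^h}\sum_{\|f\|\le L}u(\xi(f))=b\,\Th(B)\int u\,d\vartheta . \]
Thus $m^u=b\left(\int u\,d\vartheta\right)\Th$ for every $u$. This identifies $m$.
\end{proof}

\subsection{Identifying the limit}
\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{efficient}, it suffices to treat the orbit of one $\rho$. By Proposition~\ref{weight}(1),
\[ \sum_{\varphi\in\rho\cdot\MCG}W(\varphi,L)=\sum_{f\in\MCG}\chi(f)\,W(\rho\circ f,L). \]
We apply Lemma~\ref{mapping} to this sum, with the measures of Lemma~\ref{two sided}. By Proposition~\ref{weight}(2), a non-zero term has $\|f\|\le CL$, so the support condition holds.

Suppose $(\xi(f_k),f_k^{-1}\gamma_0/L_k)\to(\lambda,\lambda')$, where $\lambda\in P$ is generic and $\lambda'\in\ML$. Then $\chi(f_k)\to\chi(\lambda)$. If $\chi(\lambda)=0$, the terms tend to $0$. Otherwise $\lambda\in\RR$. For each non-peripheral $\gamma$, Lemma~\ref{sequences}(3) then gives
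\[ \frac{\ell_{\rho\circ f_k}(\gamma)}{L_k}=\frac{\ell_\rho(f_k\gamma)}{i(f_k\gamma,\gamma_0)}\cdot\frac{i(\gamma,f_k^{-1}\gamma_0)}{L_k}\longrightarrow\ell_\rho(\lambda)\,i(\gamma,\lambda'). \]
For peripheral $\gamma$, the left side tends to $0=i(\gamma,\lambda')$. So $(\rho\circ f_k,L_k)$ converges to $\ell_\rho(\lambda)\lambda'$.

Scaling preserves the null sets of $\Th$. By Fubini's theorem, the terms therefore converge to $\chi(\lambda)W_\infty(\ell_\rho(\lambda)\lambda')$ for almost every $(\lambda,\lambda')$. Lemma~\ref{mapping} now gives
\[ \lim_{L\to\infty}\frac1{L^h}\sum_{\varphi\in\rho\cdot\MCG}W(\varphi,L)=b\int_{P\cap\RR}\frac{\chi(\lambda)}{\ell_\rho(\lambda)^h}\,d\vartheta(\lambda)\cdot\int W_\infty\,d\Th . \]
Rewrite the first integral using polar coordinates, and sum over representatives $\rho$ of the orbits. Showing the dependence on $\rho$ in the notation, we obtain
\begin{equation}\label{kappa}
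\kappa=\frac b{\Th(B)}\sum_{\rho\in\HH/\MCG}\ \int_{\{\lambda\in\RR_\rho\,:\,\ell_\rho(\lambda)\le1\}}\chi_\rho\,d\Th .
\end{equation}
Each term is positive and finite by Proposition~\ref{weight}(4).
\end{proof}

Theorem~\ref{equidistribution} is the case $W(\varphi,L)=\Phi(\ell_\varphi/L)$, where $\Phi\ge0$ is continuous and compactly supported.

\begin{remark}
The group $\Stab(\rho)$ preserves $\RR$, and by Lemma~\ref{sequences}(3) it preserves $\ell_\rho$ there. The translates of $\chi$ form a partition of unity on $\RR$. So each integral in \eqref{kappa} is the Thurston volume of the realized unit ball of $\ell_\rho$, modulo $\Stab(\rho)$.
\end{remark}

\section{Counting solutions and maps}\label{applications}

\subsection{Solutions of equations}
Write $G=\langle a_i,b_i,d_j\mid[a_1,b_1]\cdots[a_g,b_g]\,d_1\cdots d_n\rangle$, and put $z_n=1$. A solution $\sigma$ of \eqref{equation} defines $\varphi$ by $a_i\mapsto x_i$, $b_i\mapsto y_i$ and $d_j\mapsto z_jc_jz_j^{-1}$. Write $|\sigma|$ for its length.

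Every class in $\HH$ arises in this way. By Lemma~\ref{size} and (H2), it arises from some $\sigma$ with $|\sigma|\le C\|\varphi\|$. The image of $\varphi$ has trivial centralizer. So the solutions that give the same class as $\sigma$ are the pairwise distinct solutions $\sigma_m$, $m\in\Z^n$, defined by
\[ x_i\mapsto r_n^{-m_n}x_ir_n^{m_n},\qquad y_i\mapsto r_n^{-m_n}y_ir_n^{m_n},\qquad z_j\mapsto r_n^{-m_n}z_jr_j^{m_j}. \]
In terms of the points $p_j=z_jr_j^{m_j}o$, we have
\begin{equation}\label{fiber length}
|\sigma_m|=\sum_{i=1}^g\big(d(p_n,x_ip_n)+d(p_n,y_ip_n)\big)+\sum_{j<n}d(p_n,p_j).
\end{equation}

\begin{lemma}\label{fiber bound}
We have $\max_j|m_j|\le CQ$, where $Q=|\sigma|+|\sigma_m|+1$.
\end{lemma}

\begin{proof}
Some standard generator of $G$ has image $u\notin Z(c_n)$. The element $u$ moves both ends of the segment $[o,r_n^{m_n}o]$ by at most $CQ$. Since quadrilaterals are thin, $u$ carries this segment into a uniformly bounded neighborhood of itself, apart from end pieces of length at most $CQ$. By (H1), the remaining middle piece has bounded length. So $|m_n|\le CQ$. Both $z_j$ and $r_n^{-m_n}z_jr_j^{m_j}$ have length at most $Q$, so $|m_j|\le CQ$ as well.
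\end{proof}

\begin{proof}[Proof of Theorem~\ref{solutions}]
Let $W(\varphi,L)$ be $L^{-n}$ times the number of solutions of length at most $L$ that give the class $\varphi$. This function is bounded by Lemma~\ref{fiber bound}, and it vanishes when $\|\varphi\|>CL$. We compute its limit along a sequence $(\varphi_k,L_k)$ that converges to a generic $\lambda$.

Choose solutions $\sigma^k$ giving $\varphi_k$, with $|\sigma^k|=O(L_k)$. Fix a non-principal ultrafilter, and let $T\supset T_\lambda$ be the tree of Lemma~\ref{tree}. Take $m_j=\lfloor t_jL_k\rfloor$ with $t_j\in\R$. By (H2), the points $p_j$ converge to points $A_j(t_j)$, where $A_j$ is a line in $T$ parametrized with speed $\ell(r_j)$. Also by (H2), $d(y,d_jy)=2d(y,A_j)$ for all $y\in T$. So $A_j$ is exactly the fixed set of $d_j$.

In the closure of $T_\lambda$, the element $d_j$ fixes a single point $P_j$, which corresponds to its lifted crown. So $A_j$ meets this closure only at $P_j$; write $P_j=A_j(\tau_j)$. Distinct lifted crowns give distinct points of $T_\lambda$. In particular, $P_n$ differs from $a_iP_n$, from $b_iP_n$, and from $P_j$ for $j<n$. The distances from $P_n$ to these points add up to $I(\lambda)$.

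Each geodesic in the limit of \eqref{fiber length} therefore runs along one line to $T_\lambda$, crosses $T_\lambda$, and leaves along another line. Along the ultrafilter, this gives
\[ \frac{|\sigma^k_{\lfloor tL_k\rfloor}|}{L_k}\longrightarrow I(\lambda)+\sum_{j=1}^ne_j\,\ell(r_j)\,|t_j-\tau_j|, \]
where $e_j=1$ for $j<n$ and $e_n=4g+n-1$.

Changing one $m_j$ by $1$ changes \eqref{fiber length} by at most $C$, so the convergence is uniform on compact sets. The number $W(\varphi_k,L_k)$ is the volume of the set of $t\in\R^n$ where the left side is at most $1$. By Lemma~\ref{fiber bound}, these sets lie in a fixed box. So along every ultrafilter, and hence in the ordinary sense,
\[ W(\varphi_k,L_k)\longrightarrow W_\infty(\lambda)=\frac{2^n\max\{0,1-I(\lambda)\}^n}{n!\,\prod_je_j\,\ell(r_j)} . \]
The function $I$ is continuous, homogeneous, and positive away from $0$. Therefore
\[ \int\max\{0,1-I\}^n\,d\Th=\Th(\{I\le1\})\int_0^1(1-v)^n\,hv^{h-1}\,dv=\frac{n!\,h!}{(h+n)!}\,\Th(\{I\le1\}). \]
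Since $N(L)=L^n\sum_\varphi W(\varphi,L)$, Theorem~\ref{main} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{commutators}]
Take $n=1$ and $c_1=c^{-1}$. No solution kills the boundary, because $c\ne1$. If a solution killed another homotopically non-trivial simple closed curve, compressing along it would write $c$ as a product of fewer than $g$ commutators. So all solutions are incompressible. At least one exists, and Theorem~\ref{solutions} applies.
\end{proof}

\begin{Example}\label{rank two}
Let $\Gamma$ be free on $a,b$, and consider $[x,y]=[a,b]$. By Nielsen's theorem, abelianization identifies $\HH$ with $SL_2(\Z)$. The quantity $\ell(x)+\ell(y)$ is the sum of the absolute values of the matrix entries, and it is comparable to $\|\varphi\|$.

The non-negative matrices in $SL_2(\Z)$ correspond to pairs of coprime positive integers, by adding the two columns. So there are asymptotically $3L^2/\pi^2$ of them with entry sum at most $L$. There are eight possible sign patterns. Here $I(\lambda)=i(\lambda,a_1)+i(\lambda,b_1)$, so Theorem~\ref{main} gives $\kappa\cdot\Th(\{I\le1\})=24/\pi^2$. With $h=2$ and $\ell(r_1)=4$, Theorem~\ref{solutions} yields $N(L)\sim L^3/\pi^2$.
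\end{Example}

\subsection{Lipschitz maps and weighted graphs}
\begin{proof}[Proof of Theorem~\ref{maps}]
In both cases $\|\varphi\|\le CF(\varphi)$. On $\ML$, the function $F$ is finite and homogeneous, and $F\ge i(\cdot,\gamma_0)/C$. We show that $F(\varphi_k)/L_k\to F(\lambda)$ whenever $(\varphi_k,L_k)$ converges to a generic $\lambda$. All limits below are taken along an arbitrary non-principal ultrafilter.

\emph{Lower bound.} We may assume that $\lim F(\varphi_k)/L_k$ is finite. Take nearly optimal equivariant maps to $Y$, and conjugate $\varphi_k$ so that a base point is sent to within bounded distance of $o$. The maps converge to an equivariant map into the tree $T$ of Lemma~\ref{tree}. Composing with the projection to the closure of $T_\lambda$ gives $F(\lambda)\le\lim F(\varphi_k)/L_k$.

The same argument applies with dual trees in place of the rescaled copies of $Y$. It shows that $F$ is lower semicontinuous on the generic laminations, and hence Borel there.

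\emph{Upper bound in case \textup{(b)}.} Take an equivariant map of the vertices to the closure of $T_\lambda$ in $T$. Choose approximating points in $Y$ for one vertex in each orbit, and extend equivariantly. This gives $\lim F(\varphi_k)/L_k\le F(\lambda)$.

\emph{Upper bound in case \textup{(a)}.} Let $u:\tS\to T$ be equivariant and $A$-Lipschitz, and fix $0<\epsilon<r<1$. Choose an invariant set $V\subset\tS$ with finitely many orbits, and an equivariant Borel map $\mathrm{pr}:\tS\to V$ that moves points by at most $\epsilon$. Approximate $u|_V$ by $\varphi_k$-equivariant maps $u_k:V\to Y$. For almost all $k$ with respect to the ultrafilter, $u_k$ is $(A+\epsilon)L_k$-Lipschitz on pairs of points at distance at most $5$.

Let $\beta_x$ be normalized area measure on the ball $B(x,r)$. Translating along the geodesic from $x$ to $y$ shows that the $L^1$-Wasserstein distance satisfies $d_W(\beta_x,\beta_y)\le\cosh(r)\,d(x,y)$. The total variation of $\beta_x-\beta_y$ is at most $Cd(x,y)/r$. Testing against $1$-Lipschitz functions gives
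\[ d_W(\mathrm{pr}_*\beta_x,\mathrm{pr}_*\beta_y)\le(\cosh r+C\epsilon/r)\,d(x,y). \]
Now send $x$ to the barycenter of $(u_k\circ\mathrm{pr})_*\beta_x$. In a Hadamard space, barycenters are $1$-Lipschitz with respect to $d_W$~\cite[Theorem 6.3]{Sturm}. So this equivariant map is locally, and hence globally, Lipschitz with constant $(A+\epsilon)(\cosh r+C\epsilon/r)L_k$. Let $\epsilon\to0$, then $r\to0$, and then $A\to F(\lambda)$. This proves the upper bound.

The stated properties of $F$ imply that $\{F\le1\}$ has positive finite measure and that $\{F=1\}$ is null. The theorem follows from Theorem~\ref{main}, applied to the indicator function of $F(\varphi)\le L$.
\end{proof}

\end{document}
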